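\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Hoskin--Deligne inequality in higher dimensions]
{Hoskin--Deligne inequality in higher dimensions, Lech's inequality and volumes of singularities}
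\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the colength of an ideal in a regular local ring of equal characteristic zero from below by its multiplicity and its first normal Hilbert coefficient.
The bound contains the inequalities of Lech and Northcott, and in dimension two it is the Hoskin--Deligne formula.
The proof rests on the integrality of a Wronskian attached to the Frobenius neighborhood of a curve, which we check in codimension one on a deformation.
As applications, we extend Pick's formula to an inequality for Newton polyhedra, and show that the volume of an isolated hypersurface singularity of dimension $n$ is at most $(n+1)!$ times its geometric genus.
The constant is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Colength and multiplicity}
Let $(R,\m)$ be a regular local ring of dimension $d\ge 2$ and $I$ an $\m$-primary ideal.
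Write $\ell$ for length and $\overline{I}$ for integral closure.
The multiplicity $e(I)$ and the first normal Hilbert coefficient $\bar e_1(I)$ are defined by
$$
\ell(R/\overline{I^m})=e(I)\binom{m+d-1}{d}-\bar e_1(I)\binom{m+d-2}{d-1}+O(m^{d-2}).
$$
Both are intersection numbers on a blow-up, and it is a basic problem to control the colength of $I$ itself by them.
There are three classical results.
\begin{itemize}
\item (Lech \cite{Lec}) $d!\,\ell(R/\overline I)\ge e(I)$.
\item (Northcott \cite{Nor}; see \cite{Hun} for integral closures) $\ell(R/\overline I)\ge e(I)-\bar e_1(I)$.
\item (Hoskin--Deligne \cite{Hos}, \cite{Del}) $\ell(R/\overline I)=e(I)-\bar e_1(I)$ if $d=2$.
\end{itemize}
For $d\ge 3$ the first two leave a gap.
Lech's inequality is asymptotically optimal, but it ignores $\bar e_1(I)$.
Northcott's bound for $I^m$ is of order $m^2$ if $d=3$ and is eventually negative if $d\ge4$, while the colength is of order $m^d$.

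The Hoskin--Deligne formula has been extended to higher dimensions for finitely supported complete ideals (see \cite{Joh}, \cite{DCr}).
This is a narrow class, since such an ideal becomes principal after blowing up closed points only.
For arbitrary ideals, Huneke, Smirnov and Validashti \cite{HSV} refined Lech's inequality using the mixed multiplicities of $\m$ and $I$.
These do not recover the Hoskin--Deligne formula.
The problem solved here is to find one inequality, valid for all ideals in all dimensions, which has Lech's leading term and is exact in dimension two.

\subsection{Hoskin--Deligne inequality}
For real numbers $a,b\ge 0$, put
$$
\Psi_d(a,b):=\int_{[0,1]^{d-1}}\Bigl(a-\frac{2b}{d-1}(s_1+\dots+s_{d-1})\Bigr)_{+}\,ds,
$$
where $y_+:=\max\{y,0\}$.
Integrating the linear function over the cube, and over the simplex $\sum s_i\le 1$, gives
\begin{equation}\label{Psibounds}
\Psi_d(a,b)\ge a-b,\qquad d!\,\Psi_d(a,b)\ge da-2b.
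\end{equation}

\begin{theorem}[Theorem~\ref{HD}]\label{IntroHD}
Let $R$ be a regular local ring of dimension $d\ge2$ containing $\mathbb{Q}$, and let $I$ be an $\m$-primary ideal. Then
$$
\ell(R/\overline I)\ge \Psi_d\bigl(e(I),\bar e_1(I)\bigr).
$$
In particular,
\begin{equation}\label{linearHD}
d!\,\ell(R/\overline I)\ge d\,e(I)-2\bar e_1(I).
\end{equation}
\end{theorem}

Northcott's inequality follows by \eqref{Psibounds}.
The right hand side of \eqref{linearHD} exceeds $e(I)$ by a weighted sum of the discrepancies of the Rees valuations of $I$ (Lemma~\ref{RR}), so Lech's inequality follows with a correction term.
For $d=2$, both inequalities of the theorem are equalities.
The first is attained in every dimension (Example~\ref{sharp}).

\subsection{Colengths and curve singularities}
Theorem~\ref{IntroHD} is derived from a statement on curves which holds in any characteristic.
Let $k$ be an algebraically closed field and $R=k[[x_1,\dots,x_d]]$.
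For a reduced curve $C\subset \Spec R$, let $\delta(C)$ be the colength of $\cO_C$ in its normalization, and let $(I\cdot C)$ be the sum of the orders of $I$ along the branches of $C$.

\begin{theorem}[Theorem~\ref{curvethm}]\label{Introcurve}
For any $\m$-primary ideal $I$ and any reduced complete intersection curve $C\subset\Spec R$, we have
$$
\ell(R/I)\ge \Psi_d\bigl((I\cdot C),\delta(C)\bigr).
$$
\end{theorem}

In characteristic $p$, we replace $I$ by a Frobenius power and restrict it to a thickening of $C$.
This combines familiar devices: the Frobenius proof of Lech's inequality (cf.\ \cite{Han}), the filtration by the order of vanishing along a curve (cf.\ \cite{Bos}), and the truncated symmetric powers which occur in Frobenius direct images (cf.\ \cite{Sun}).

The main difficulty comes from the singular branches of $C$.
Estimating each graded piece separately replaces $2\delta(C)$ by the larger order of the Jacobian ideal, and this already loses the case $d=2$.
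We therefore estimate all pieces at once, through a determinant.
After a one-parameter perturbation of a branch, the parametrization is an immersion outside a set of codimension two.
The determinant is regular there, hence everywhere, and we restrict it to the original branch (Proposition~\ref{integral}).
This is an elementary instance of the principle that effectivity on test curves can be checked in codimension one, which is formulated for Artin stacks in \cite[Theorem~1.1]{Eno3}.

\subsection{Applications}
Let $(X,0)$ be an isolated complete intersection singularity of dimension $n\ge2$ over $\mathbb{C}$, and let $\pi\colon Y\to X$ be a resolution.
Its geometric genus and its volume are
$$
p_g:=\ell(\omega_X/\pi_*\omega_Y),\qquad
\vol(X,0):=\limsup_{m\to\infty}\frac{n!}{m^n}\,\ell(\omega_X^{\otimes m}/\pi_*\omega_Y^{\otimes m}).
$$
If $n=2$, the volume is $-K^2$, where $K$ is the canonical cycle of the minimal resolution.
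In his work on Durfee's conjecture, Enokizono proved $-K^2\le 6p_g$ for surfaces in $\mathbb{C}^3$, and an analogous inequality in any codimension, by means of slope equalities of fibered surfaces (\cite{Eno1}, \cite{Eno2}).
We extend the hypersurface case to all dimensions.

\begin{theorem}[Theorem~\ref{volthm}]\label{Introvol}
If $(X,0)\subset(\mathbb{C}^{n+r},0)$ with $r\ge1$, then
$$
\vol(X,0)\le \frac{(n+r)!}{r}\,p_g.
$$
In particular, $\vol(X,0)\le (n+1)!\,p_g$ for hypersurfaces, and this constant is optimal.
\end{theorem}

This bounds $p_g$ from below.
The Durfee--Saito inequality $(n+1)!\,p_g<\mu$ bounds it from above; for its recent proofs, which also use the Frobenius map, see \cite{LYZ} and the references there.
For $r\ge2$ we do not obtain the optimal constant (Question~\ref{ques}).

Another application is an inequality for the number of lattice points under a Newton polyhedron, which is Pick's formula in the plane (Corollary~\ref{Pick}).

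\subsection{Structure of the paper}
Section~\ref{sec:W} introduces the Wronskians and proves their integrality.
Theorem~\ref{Introcurve} is proved in Section~\ref{sec:C}.
In Section~\ref{sec:HD} we apply it to general curve sections and obtain Theorem~\ref{IntroHD}.
Section~\ref{sec:V} treats volumes of singularities.

\section{Wronskians on Frobenius neighborhoods}\label{sec:W}

In this section, $k$ is an algebraically closed field of characteristic $p>0$, $q>1$ is a power of $p$, and $d\ge2$.
The letter $b$ denotes an element of $\{0,\dots,q-1\}^{d-1}$, and $r_j$ is the number of $b$ with $|b|:=\sum b_i=j$.
We fix an integer $l\ge1$ and put $\rho:=\sum_{j<l}r_j$.

\subsection{Immersive parametrizations}
For a projective module $M$ of rank $d-1$ over a $k$-algebra, let $T^j(M)$ be the degree $j$ part of $\Sym(M)/(m^q\mid m\in M)$.
If $m=(m_1,\dots,m_{d-1})$ is a basis of $M$, then the monomials $m^b$ with $|b|=j$ form a basis of $T^j(M)$.
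For an automorphism $\Gamma$ of $M$, we have
\begin{equation}\label{detT}
\det T^j(\Gamma)=(\det\Gamma)^{jr_j/(d-1)}.
\end{equation}
Indeed, the left hand side is a character of $\mathrm{GL}_{d-1}$, and the exponent is read off from scalar matrices.

Let $S$ be a Noetherian $k$-algebra, $\tau\in S$, and $O:=S[t]/(t^q-\tau)$.
We denote the $S$-derivation $d/dt$ of $O$ by a prime.
Let $\phi=(\phi_1,\dots,\phi_d)\in O^d$.
Since $\phi_i^q\in S$, we can define
$$
B:=S[x_1,\dots,x_d]/(x_1^q-\phi_1^q,\dots,x_d^q-\phi_d^q).
$$
Let $\alpha\colon B\to O$ be the $S$-algebra map with $\alpha(x_i)=\phi_i$, and put
$$
\n:=\ker\alpha,\qquad M:=\Bigl\{(a_i)\in O^d\Bigm| \sum_i a_i\phi_i'=0\Bigr\}.
$$
By the chain rule, $\nabla u:=(\alpha(\partial u/\partial x_i))_i$ defines a map $\nabla\colon\n/\n^2\to M$.
We call $\phi$ \emph{immersive} if $\phi_1',\dots,\phi_d'$ generate the unit ideal of $O$.

\begin{lemma}\label{immersive}
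If $\phi$ is immersive, then $\alpha$ is surjective, $M$ is projective of rank $d-1$ over $O$, and $\nabla$ induces isomorphisms $\n^j/\n^{j+1}\cong T^j(M)$.
The formation of $M$, of $B/\n^j$ and of these isomorphisms commutes with any base change $S\to S'$.
\end{lemma}

\begin{proof}
We may assume that $S$ is local.
Then $O$ is local, and we may assume that $\phi_1'$ is a unit.
The map
$$
S[X]/(X^q-\phi_1^q)\to O,\qquad X\mapsto\phi_1,
$$
is a map of free $S$-modules of rank $q$.
Over an algebraic closure $\kappa$ of the residue field, $O$ becomes $\kappa[s]/(s^q)$, and $\phi_1$ becomes a constant plus a generator of the maximal ideal.
Hence the map is an isomorphism by Nakayama's lemma.

For $i\ge2$, write $\phi_i=h_i(\phi_1)$ with $h_i\in S[X]$, and put $y_i:=x_i-h_i(x_1)$.
Then
$$
B\cong O[y_2,\dots,y_d]/(y_2^q,\dots,y_d^q),\qquad \n=(y_2,\dots,y_d).
$$
The vectors $\nabla y_i=\mathbf{e}_i-h_i'(\phi_1)\mathbf{e}_1$ form a basis of $M$, because $\phi_i'=h_i'(\phi_1)\phi_1'$.
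All assertions follow from this description.
\end{proof}

\begin{definition}[Wronskian]\label{Wdef}
Suppose that $\phi$ is immersive and that $M$ has an $O$-basis $m$.
The elements
\begin{equation}\label{basis}
t^a m^b\qquad (0\le a<q,\ |b|<l)
\end{equation}
form an $S$-basis of $\bigoplus_{j<l}\n^j/\n^{j+1}$.
Order them once and for all, and lift them to an $S$-basis of $B/\n^l$.
For $u=(u_1,\dots,u_{q\rho})\in B^{q\rho}$, the \emph{Wronskian} $W_m(u)\in S$ is the determinant of the images of the $u_i$ with respect to this basis.
\end{definition}

Two choices of lifts differ by a unipotent matrix.
Thus $W_m(u)$ is well defined, and it commutes with base change.

\subsection{Integrality}
Now let $S=k[[\tau]]$ and $O=k[[t]]$, with fraction fields $F=k((\tau))$ and $L=k((t))$.
Suppose that $\phi\in O^d$ satisfies $\phi'\neq0$.
Then $\phi$ is immersive over $F$, although it need not be so over $S$.
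Each $L$-basis $m$ of $M\otimes_SF$ therefore defines Wronskians with values in $F$.

\begin{proposition}\label{integral}
There is an $L$-basis $m$ of $M\otimes_S F$, contained in $O^d$, with the following properties.

\smallskip\noindent
$(1)$ The maximal minors of the matrix with rows $m_1,\dots,m_{d-1}$ generate the ideal $(\phi_1',\dots,\phi_d')$ of $O$.

\smallskip\noindent
$(2)$ $W_m(u)\in S$ for every $u\in B^{q\rho}$.
\end{proposition}

\begin{proof}
We may assume that $\phi_1'\ne0$.
Put $\widehat S:=k[[\tau,\varepsilon]]$, $\widehat O:=k[[t,\varepsilon]]$ and
$$
\widehat\phi:=(\phi_1,\ \phi_2+\varepsilon t,\ \phi_3,\dots,\phi_d).
$$
Let $\widehat B$ and $\widehat M$ be the corresponding objects over $\widehat S$.
A prime ideal of $\widehat O$ containing $\phi_1'$ and $\phi_2'+\varepsilon$ contains $t$, and hence is maximal.
So $\widehat\phi$ is immersive over both $\widehat S[1/\tau]$ and $\widehat S[1/\varepsilon]$.

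The module $\widehat M$ is a second syzygy over the two-dimensional regular local ring $\widehat O$, so it is free of rank $d-1$.
Let $\widehat m$ be a basis, and let $m$ be its reduction modulo $\varepsilon$.
By base change along $\widehat S[1/\tau]\to F$, $\varepsilon\mapsto0$, it is a basis of $M\otimes_SF$.

Let $\Delta\in\widehat O^d$ be the vector of signed maximal minors of $\widehat m$.
On the punctured spectrum of $\widehat O$, the module $\widehat M$ is a subbundle of corank one, and both $\Delta$ and $\widehat\phi'$ generate its annihilator.
Thus $\Delta=w\,\widehat\phi'$ for a unit $w$ on the punctured spectrum.
Since $\widehat O$ is normal, $w$ is a unit of $\widehat O$.
Putting $\varepsilon=0$ gives (1).

For (2), lift $u$ to $\widehat u\in\widehat B^{q\rho}$.
The Wronskians of $\widehat u$ with respect to $\widehat m$ over $\widehat S[1/\tau]$ and over $\widehat S[1/\varepsilon]$ agree over $\widehat S[1/\tau\varepsilon]$.
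Hence
$$
W_{\widehat m}(\widehat u)\in \widehat S[1/\tau]\cap\widehat S[1/\varepsilon]=\widehat S.
$$
Its image under $\widehat S[1/\tau]\to F$ is $W_m(u)$, which therefore lies in $S$.
\end{proof}

\begin{remark}
If $\phi$ is not immersive, then by (1) the basis $m$ spans a proper submodule of $M$.
This is what makes (2) stronger than the corresponding statement for a basis of $M$.
\end{remark}

\section{Colength of ideals along curves}\label{sec:C}

\subsection{Complete intersection curves}
Let $k$ be an algebraically closed field and $R=k[[x_1,\dots,x_d]]$ with $d\ge2$.
Let $\fc=(g_1,\dots,g_{d-1})$ be an ideal such that $\cO_C=R/\fc$ is reduced of dimension one.
Let $\p_\nu$ be the minimal primes of $\fc$, and write the normalization as
$$
\cO_C\hookrightarrow\prod_\nu k[[t_\nu]],\qquad x\mapsto(\phi_\nu)_\nu .
$$
Each $\phi_\nu$ is birational onto its image, so $\phi_\nu'\ne0$.
Let $c_\nu$ be the order of the conductor on the branch $\nu$.
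We use the following classical facts (\cite[Chapter~IV]{Ser}, \cite{Pie}).
A generator of $\omega_C$ has a pole of order $c_\nu$ on the branch $\nu$, and
\begin{equation}\label{conductor}
\sum_\nu c_\nu=2\delta(C),\qquad
\ord_{t_\nu}(J)=c_\nu+\min_i\ord_{t_\nu}(\phi_{\nu,i}'),
\end{equation}
where $J$ is generated by the maximal minors $J_1,\dots,J_d$ of the Jacobian matrix of $g_1,\dots,g_{d-1}$.
The second formula expresses that $\omega_C$ is generated by $\pm dx_i/J_i$.

For commensurable subspaces $P,P'$ of a $k$-vector space, put
$$
[P:P']:=\dim_k P/(P\cap P')-\dim_k P'/(P\cap P').
$$
This index is additive in chains.
If the ambient space has a finite filtration, then $[P:P']$ is the sum of the indices of the induced graded pieces.

\subsection{The inequality}

\begin{theorem}\label{curvethm}
For any $\m$-primary ideal $I\subset R$, we have
$$
\ell(R/I)\ge\Psi_d\bigl((I\cdot C),\delta(C)\bigr).
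$$
\end{theorem}

\begin{proof}
Put $a_\nu:=\ord_{t_\nu}(I)$, $a:=\sum_\nu a_\nu=(I\cdot C)$ and $\delta:=\delta(C)$.
In Steps~1--4, we assume that $k$ has characteristic $p>0$, and use $q,l,r_j,\rho$ as in Section~\ref{sec:W}.

\smallskip\noindent
{\bf Step 1.}
Put $A:=R/(\fc^l+\fc^{[q]})$.
Since the $g_i$ form a regular sequence, $R$ is flat over $k[[g_1,\dots,g_{d-1}]]$.
Hence
\begin{equation}\label{grA}
\fc^jA/\fc^{j+1}A=\bigoplus_{|b|=j}\cO_C\,g^b\qquad(j<l)
\end{equation}
is free over $\cO_C$.
It follows that no $A/\fc^jA$ has an embedded prime.
So $A$ injects into $Q:=\prod_\nu A_{\p_\nu}$, and the filtration $\fc^jQ$ induces the filtration $\fc^jA$ on $A$.

\smallskip\noindent
{\bf Step 2.}
We enlarge $A$ inside $Q$.
Apply Section~\ref{sec:W} to $\phi_\nu$, with $\tau_\nu=t_\nu^q$, $S_\nu=k[[\tau_\nu]]$ and $F_\nu=k((\tau_\nu))$.
Let $B_\nu$ and $M_\nu$ be the resulting objects.
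The ring $R$ is free over its subring $R^q$ of $q$-th powers, with basis the monomials whose exponents are less than $q$.
Therefore
$$
B_\nu=R\otimes_{R^q}S_\nu,
$$
where $R^q\to S_\nu$ sends $u^q$ to $u(\phi_\nu)^q$.
The image of this map is $(R/\p_\nu)^q$, whose fraction field is $F_\nu$.
Since $\fc R_{\p_\nu}=\p_\nu R_{\p_\nu}$, we obtain
$$
B_\nu\otimes_{S_\nu}F_\nu=R_{\p_\nu}/\fc^{[q]}R_{\p_\nu}.
$$
The ideal $\n$ of this algebra is generated by $\fc$, and the quotient by $\n^l$ is $A_{\p_\nu}$.

Let $\widetilde A_\nu\subset A_{\p_\nu}$ be the image of $B_\nu$.
By Lemma~\ref{immersive}, it is a free $S_\nu$-module of rank $q\rho$.
The ring $\widetilde A:=\prod_\nu\widetilde A_\nu$ contains $A$.
We have $I^{[q]}\widetilde A_\nu=\tau_\nu^{a_\nu}\widetilde A_\nu$, whence
\begin{equation}\label{lengthtilde}
\dim_k\widetilde A/I^{[q]}\widetilde A=q\rho a.
\end{equation}

\smallskip\noindent
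{\bf Step 3.}
We show that
\begin{equation}\label{index}
\dim_k\widetilde A/A\le\sum_{j<l}r_j\Bigl(\delta+\frac{2j\delta}{d-1}\Bigr).
\end{equation}
For a basis $m$ of $M_\nu\otimes F_\nu$, let $\Lambda_\nu(m)\subset A_{\p_\nu}$ be the $S_\nu$-span of lifts of the elements \eqref{basis}.
Its $j$-th graded piece is $\bigoplus_{|b|=j}k[[t_\nu]]\,m^b$.
We use two bases: the basis $m_\nu$ of Proposition~\ref{integral}, and $\nabla g=(\nabla g_1,\dots,\nabla g_{d-1})$.
The modules compared below are commensurable, being full lattices over $k[[z^q]]$ for a lift $z\in R$ of a parameter of $\cO_C$.

Choose $u\in B_\nu^{q\rho}$ mapping to an $S_\nu$-basis of $\widetilde A_\nu$.
By Proposition~\ref{integral}~(2),
$$
[\widetilde A_\nu:\Lambda_\nu(m_\nu)]=-\ord_{\tau_\nu}W_{m_\nu}(u)\le0.
$$
Write $\nabla g=\Gamma m_\nu$ with $\Gamma\in\mathrm{GL}_{d-1}(k((t_\nu)))$.
Comparing maximal minors, we get $\ord_{t_\nu}\det\Gamma=c_\nu$ from Proposition~\ref{integral}~(1) and \eqref{conductor}.
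By \eqref{detT},
$$
[\Lambda_\nu(m_\nu):\Lambda_\nu(\nabla g)]=\sum_{j<l}\frac{jr_j}{d-1}\,c_\nu.
$$
Finally, \eqref{grA} gives
$$
\Bigl[\prod_\nu\Lambda_\nu(\nabla g):A\Bigr]=\rho\delta.
$$
Adding these three relations and using $\sum c_\nu=2\delta$, we obtain \eqref{index}.

\smallskip\noindent
{\bf Step 4.}
The cokernel of $R/I^{[q]}\to\widetilde A/I^{[q]}\widetilde A$ is a quotient of $\widetilde A/A$.
Hence \eqref{lengthtilde} and \eqref{index} give
$$
q^d\,\ell(R/I)=\ell(R/I^{[q]})\ge\sum_{j<l}r_j\Bigl(qa-\delta-\frac{2j\delta}{d-1}\Bigr).
$$
The expression in parentheses is non-increasing in $j$, and it is positive for $j=0$ if $q$ is large.
Choose $l$ so that exactly the positive terms occur.
Dividing by $q^d$, we get
$$
\ell(R/I)\ge\frac1{q^{d-1}}\sum_b\Bigl(a-\frac{2\delta}{d-1}\sum_{i=1}^{d-1}\frac{b_i+1/2}{q}\Bigr)_+.
$$
This is a Riemann sum for $\Psi_d(a,\delta)$, and the claim follows as $q\to\infty$.

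\smallskip\noindent
{\bf Step 5.}
Suppose that $k$ has characteristic $0$.
An isolated complete intersection singularity is finitely determined, so we may assume that the $g_i$ are polynomials.
The ideal $I$ is also generated by polynomials, as it is $\m$-primary.
Take an affine representative of $C$ which is smooth away from the origin.
This curve, its normalization $\widetilde C$ and the ideal $I$ are defined over a finitely generated subring of $k$.
After localizing this ring, we may assume that $\widetilde C$ is smooth over it and that $\widetilde C\to C$ is finite and an isomorphism away from the origin.
By generic freeness, we may also assume that the models of $\cO_C$, $R/I$, $\cO_{\widetilde C}/\cO_C$ and $\cO_{\widetilde C}/I\cO_{\widetilde C}$ are free.
A geometric closed fiber then gives a reduced complete intersection curve and an ideal in positive characteristic with the same numbers $\ell(R/I)$, $\delta$ and $a$.
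So the claim follows from Step~4.
\end{proof}

\section{Hoskin--Deligne inequality}\label{sec:HD}

\subsection{General curve sections}
Let $k$ be an algebraically closed field of characteristic $0$.
Let $(X,0)\subset(\mathbb{A}^d,0)$ be a complete intersection of dimension $n\ge2$ which is smooth away from $0$.
We allow $X=\mathbb{A}^d$.
Let $\fa\subset\cO_{X,0}$ be primary to the maximal ideal.
Take a projective resolution $\pi\colon Y\to X$ which is an isomorphism away from $0$ and satisfies $\fa\cO_Y=\cO_Y(-Z)$ for a divisor $Z$.
Let $K:=K_Y-\pi^*K_X$ be the relative canonical divisor, supported over $0$.
Recall that $e(\fa)=Z\cdot(-Z)^{n-1}$ (\cite{Ram}).

\begin{lemma}\label{section}
Let $C\subset X$ be cut out by $n-1$ general linear combinations $g_1,\dots,g_{n-1}$ of generators of $\fa$.
Then $C$ is a reduced complete intersection curve near $0$, and
$$
(\fa\cdot C)=e(\fa),\qquad 2\delta(C)=(n-1)e(\fa)-K\cdot(-Z)^{n-1}.
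$$
\end{lemma}

\begin{proof}
The divisors $\mathrm{div}_Y(g_i)-Z$ are general members of a base point free linear system.
By Bertini's theorem, their intersection $\widetilde C$ is a smooth curve which meets $\pi^{-1}(0)$ in finitely many points.
It is isomorphic to $C$ away from $0$.
So $C$ is a generically reduced complete intersection curve, hence reduced, and $\widetilde C$ is its normalization.

For a divisor $D$ supported over $0$, we have $D\cdot\widetilde C=D\cdot(-Z)^{n-1}$.
Taking $D=Z$ gives the first formula.
Let $\sigma$ be a generator of $\omega_X$.
The residue of $\sigma/(g_1\cdots g_{n-1})$ generates $\omega_C$, so its divisor on $\widetilde C$ has degree $-2\delta(C)$.
By adjunction on $Y$, this divisor is $(K-(n-1)Z)|_{\widetilde C}$.
This gives the second formula.
\end{proof}

The next lemma is a standard consequence of the Riemann--Roch theorem.

\begin{lemma}\label{RR}
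If $X=\mathbb{A}^d$ and $\fa=I$, then
$$
2\bar e_1(I)=(d-1)e(I)-K\cdot(-Z)^{d-1}.
$$
\end{lemma}

\begin{proof}
Extend $\pi$ to a birational morphism $Y\to\mathbb{P}^d$ which is an isomorphism away from $0$.
It factors through a morphism $h\colon Y\to\overline Y$ to the normalized blow-up of $I$.
Since $\overline Y$ is normal, the sheaves $R^ih_*\cO_Y$ with $i>0$ have supports of dimension at most $d-2$.
By relative Serre vanishing on $\overline Y$, the length of $R^i\pi_*\cO_Y(-mZ)$ is then $O(m^{d-2})$ for $i>0$.
As $\pi_*\cO_Y(-mZ)=\overline{I^m}$, the Riemann--Roch theorem gives
\begin{align*}
\ell(R/\overline{I^m})&=\chi(\cO_Y)-\chi(\cO_Y(-mZ))+O(m^{d-2})\\
&=\frac{e(I)}{d!}m^d+\frac{K\cdot(-Z)^{d-1}}{2(d-1)!}m^{d-1}+O(m^{d-2}).
\end{align*}
By the definition of $\bar e_1(I)$, the coefficient of $m^{d-1}$ is also equal to
$\bigl((d-1)e(I)-2\bar e_1(I)\bigr)/\bigl(2(d-1)!\bigr)$.
\end{proof}

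\subsection{Proof of the main theorem}

\begin{theorem}\label{HD}
Let $R$ be a regular local ring of dimension $d\ge2$ containing $\mathbb{Q}$, and let $I$ be an $\m$-primary ideal.
Then
$$
\ell(R/\overline I)\ge\Psi_d\bigl(e(I),\bar e_1(I)\bigr)\ge\frac{d\,e(I)-2\bar e_1(I)}{d!}.
$$
\end{theorem}

\begin{proof}
We may assume that $I=\overline I$.
Integral closures of $\m$-primary ideals commute with completion and with extension of the coefficient field in characteristic $0$ (see \cite[Chapters~9 and 19]{HuSw}).
So we may assume that $R=\cO_{\mathbb{A}^d,0}$ over an algebraically closed field.
By Lemmas~\ref{section} and \ref{RR}, a general curve section $C$ satisfies
$$
(I\cdot C)=e(I),\qquad \delta(C)=\bar e_1(I).
$$
Now apply Theorem~\ref{curvethm} and \eqref{Psibounds}.
\end{proof}

\subsection{Examples}

\begin{example}\label{sharp}
(1) Let $I=I_0R+(x_3,\dots,x_d)$, where $I_0\subset k[[x_1,x_2]]$ is integrally closed and primary to the maximal ideal.
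The colength, $e$ and $\bar e_1$ of $I$ are those of $I_0$, and $2\bar e_1(I_0)\le e(I_0)$ by Lemma~\ref{RR}.
Thus the linear function defining $\Psi_d$ is non-negative on the cube, and
$$
\Psi_d(e(I),\bar e_1(I))=e(I)-\bar e_1(I)=\ell(R/I).
$$

\smallskip\noindent
(2) For any $I$, the ratio of the two sides of \eqref{linearHD} for $I^m$ tends to $1$ as $m\to\infty$.

\smallskip\noindent
(3) Let $I$ be the integral closure of $(x^2,y^3,z^7)\subset k[[x,y,z]]$.
Then $e(I)=42$.
A general curve section has semigroup $\langle6,14,21\rangle$, so $\bar e_1(I)=22$.
The inequalities of Lech and Northcott give the lower bounds $7$ and $20$ for the colength.
Theorem~\ref{HD} gives $\Psi_3(42,22)=20+1/363$, and hence the true value $21$.
\end{example}

Let $P\subset\mathbb{R}^d_{\ge0}$ be the Newton polyhedron of an $\m$-primary monomial ideal.
Let $V$ be the volume of $\mathbb{R}^d_{\ge0}\setminus P$, and let $V_i$ be the $(d-1)$-dimensional volume of the part of this set in the $i$-th coordinate hyperplane.
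Let $V_\partial$ be the sum of the volumes of the compact facets of $P$, each normalized so that a fundamental cell of the lattice in its hyperplane has volume $1$.

\begin{corollary}\label{Pick}
We have
$$
\#(\mathbb{Z}^d_{\ge0}\setminus P)\ge V+\frac1d\Bigl(\sum_{i=1}^dV_i-V_\partial\Bigr).
$$
\end{corollary}

\begin{proof}
Let $I$ be the monomial ideal.
By Ehrhart's theorem,
$$
\ell(R/\overline{I^m})=\#(\mathbb{Z}^d_{\ge0}\setminus mP)=Vm^d+\frac12\Bigl(\sum_iV_i-V_\partial\Bigr)m^{d-1}+O(m^{d-2}).
$$
Hence $e(I)=d!\,V$ and $(d-1)e(I)-2\bar e_1(I)=(d-1)!\,(\sum_iV_i-V_\partial)$.
The claim is now \eqref{linearHD}.
\end{proof}

\section{Volumes of complete intersection singularities}\label{sec:V}

Let $(X,0)\subset(\mathbb{C}^{n+r},0)$ be an isolated complete intersection singularity of dimension $n\ge2$, with $r\ge1$.
By finite determinacy, we may assume that it is algebraic.
The adjoint ideal $\fa\subset\cO_{X,0}$ is defined by $\pi_*\omega_Y=\fa\,\omega_X$, so that $p_g=\ell(\cO_{X,0}/\fa)$.
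Since $\fa^m\omega_X^{\otimes m}\subset\pi_*\omega_Y^{\otimes m}$, the volume vanishes if $p_g=0$, and otherwise
\begin{equation}\label{vole}
\vol(X,0)\le e(\fa).
\end{equation}

\subsection{A Durfee-type inequality}

\begin{theorem}\label{volthm}
If $p_g>0$, then
$$
p_g\ge \Psi_{n+r}\Bigl(1,\frac n2\Bigr)e(\fa)\ge\frac{r}{(n+r)!}\,\vol(X,0).
$$
For $r=1$, the constant $1/(n+1)!$ cannot be increased.
\end{theorem}

\begin{proof}
Choose $Y$, $Z$, $K$ and $C$ as in Lemma~\ref{section}.
The definition of $\fa$ gives $\cO_Y(-Z)\subset\cO_Y(K)$, so $K+Z$ is effective.
Since $-Z$ is $\pi$-nef, we have $(K+Z)\cdot(-Z)^{n-1}\ge0$.
Therefore
$$
2\delta(C)=n\,e(\fa)-(K+Z)\cdot(-Z)^{n-1}\le n\,e(\fa).
$$
Let $I$ be the inverse image of $\fa$ in the local ring of $\mathbb{C}^{n+r}$.
It has colength $p_g$, and $(I\cdot C)=e(\fa)$.
The function $\Psi_{n+r}$ is homogeneous of degree one and non-increasing in its second variable.
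So Theorem~\ref{curvethm} gives the first inequality.
The second follows from \eqref{Psibounds} and \eqref{vole}.

For the cone over a smooth hypersurface of degree $D>n$ in $\mathbb{P}^n$, we have
$$
p_g=\binom{D}{n+1},\qquad \vol(X,0)=D(D-n)^n.
$$
The ratio $p_g/\vol(X,0)$ tends to $1/(n+1)!$ as $D\to\infty$.
\end{proof}

\subsection{Higher codimension}
For the cone over a smooth complete intersection of $r$ hypersurfaces of degree $D$, the ratio $\vol(X,0)/p_g$ tends to
$$
c_{n,r}:=\frac{r^n\,(n+r)!}{r!\,S(n+r,r)}
$$
as $D\to\infty$, where $S(n+r,r)$ is the Stirling number of the second kind.
Since $r!\,S(n+r,r)\le r^{n+r}$, we have $c_{n,r}\ge(n+r)!/r^r$.
Thus the constant in Theorem~\ref{Introvol} is optimal up to a factor of at most $r^{r-1}$, which does not depend on $n$.
For $n=2$ and $r\ge2$, the bound in \cite{Eno2} is better than ours.
We have not been able to answer the following question.

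\begin{question}\label{ques}
Does $\vol(X,0)\le c_{n,r}\,p_g$ hold for $n\ge3$ and $r\ge2$?
\end{question}

\end{document}
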